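\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\newtheorem{lemma}{Lemma}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\T{\mathbb T}
\def\E{\mathbf E}
\def\Var{\mathbf{Var}}
\def\cE{\mathcal E}
\def\cO{\mathcal O}
\def\cP{\mathcal P}
\def\sT{\mathsf T}
\def\bx{\mathbf x}
\def\bm{\mathbf m}
\def\la{\langle}
\def\ra{\rangle}

\title{The exponents $3/2$ and $5/3$ for perturbations of a hyperbolic
equilibrium point in multi-component systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study one-dimensional lattice gases with finitely many states per site,
several conservation laws and product stationary measures, at a strictly
hyperbolic equilibrium point. The jump rates are fixed. Neither attractivity
nor integrability is assumed.

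When all characteristic fields are genuinely nonlinear, we prove that every
normal mode has the KPZ dynamical exponent: a fluctuation of wave number $k$
is transported rigidly up to time $|k|^{-3/2+o(1)}$ and is then lost, in a
time-averaged sense. We also allow modes without self-coupling which are
driven by genuinely nonlinear ones, and prove that their exponent is $5/3$.
These are the values predicted by nonlinear fluctuating hydrodynamics for
sound and heat modes. The time-averaged variance of the current across a
characteristic is $t^{2/3+o(1)}$ and $t^{3/5+o(1)}$, respectively.
\end{abstract}

\section{Introduction}

Perturb an equilibrium of an asymmetric particle system by a profile of width
$\ell$ and height $\ell^{-b}$. Sepp\"al\"ainen \cite{Se} showed for the stick
process that the perturbation follows the Burgers equation on the time scale
$\ell^{1+b}$ whenever $0<b<1/2$. T\'oth and Valk\'o \cite{TV1} obtained this
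for a general class with one conservation law, for smooth solutions and
$b<1/5$. Valk\'o \cite{V} treated two conservation laws in the same range and
found two decoupled equations. The conjectured threshold is $b=1/2$. There
the perturbation is as small as the thermal fluctuations, and the time scale
is $\ell^{3/2}$.

Nonlinear fluctuating hydrodynamics \cite{vB,Sp,SS,PSS} predicts what happens
at this threshold. A genuinely nonlinear mode of wavelength $\ell$ should
live for a time $\ell^{3/2}$, although it is coupled to the other modes. A
mode which has no self-coupling and is driven by such modes should live for a
time $\ell^{5/3}$. The standard examples are sound and heat in a
one-dimensional fluid.

For one conservation law the exponent $3/2$ has been obtained by exact
solution \cite{FS}, by coupling \cite{BS,BKS}, and by comparing resolvents
with that of a solvable model \cite{QV}. For several conservation laws, the
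sharp results we know in the literature concern integrable models
\cite{CGHSU}, harmonic chains \cite{JKO}, or scalings which lead to stochastic
Burgers equations \cite{BFS,CCGO}. The resolvent method of \cite{LQSY} is more
robust, but it only places the diffusivity between $t^{1/4}$ and $t^{1/2}$,
while the predicted order is $t^{1/3}$. See \cite{BG} for such bounds with two
conserved quantities.

In this paper we prove both predictions for the models of \cite{V}, with any
number of conserved quantities. Apart from product stationary measures and
irreducibility, our hypotheses involve only the first two derivatives of the
macroscopic flux.

The proof has three parts. First we replace the generator, on polynomials of
logarithmic degree in the conserved fields, by that of a system of Burgers
equations. This step combines Yau's computation with local Gibbs states
\cite{Y}, the Onsager relation of \cite{TV2} and the comparison idea of
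\cite{QV}; for the Burgers generator on Fock space see \cite{GP}. Next we
construct a test function from the ground state energy of a random field
Ising chain. Two ideas used here come from work on the periodic KPZ equation
\cite{GK,DGK}: averaging over an independent stationary profile, and
estimating an overlap by the probability that planar Brownian motion stays in
a wedge. Finally, we use this test function and the difference of the
characteristic speeds to improve the diffusive estimate repeatedly. The
exponents obtained converge to $3/2$ and $5/3$.

\section{Microscopic models}

\subsection{State space and dynamics}

Let $\T^n=\Z/n\Z$ and let $\Omega$ be a finite set. The conserved quantities
are the components of $\zeta:\Omega\to\Z^N$, and
$1,\zeta^1,\dots,\zeta^N$ are linearly independent. In a configuration
$\omega\in\Omega^{\T^n}$, a pair $(\omega_x,\omega_{x+1})=(a,b)$ changes to
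$(a',b')$ at rate $r(a,b;a',b')$. The generator is denoted by $L$. We assume
the following.
\begin{enumerate}[(A)]
\item Jumps of positive rate preserve $\zeta(a)+\zeta(b)$.
\item For every $l$, any two elements of $\Omega^l$ with the same sum of
$\zeta$ are joined by a chain of jumps of positive rate and reversals of such
jumps, all inside the interval.
\item There are a strictly positive probability measure $\pi$ and a function
$R$ on $\Omega$ such that
\[
\sum_{a',b'}\Big\{\frac{\pi(a')\pi(b')}{\pi(a)\pi(b)}\,r(a',b';a,b)
-r(a,b;a',b')\Big\}=R(b)-R(a).
\]
\end{enumerate}
Condition (C) is equivalent to the cyclic condition of \cite{V}. Condition
(B) follows from the spectral gap condition of that paper. We need no
quantitative bound on the gap.

\subsection{Stationary measures and fluxes}

By (C) the product of the measures $\pi$ is stationary. We write $\E$ for
expectation under this measure and for the stationary process, and
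$\|\cdot\|$ for the $L^2$ norm. By (A), condition (C) is unchanged when $\pi$
is tilted exponentially by $\zeta$. Hence $\pi$ may represent any interior
point of the physical domain.

Let $\phi=(\phi^1,\dots,\phi^N)$ be an affine function of $\zeta$ with mean
zero and identity covariance. Let $\pi_\theta$ be the probability measure
proportional to $e^{\theta\cdot\phi}\pi$, and let $\theta(m)$ be the parameter
for which $\phi$ has mean $m$. Put $\Pi(\theta)=\pi_\theta(R)$ and
\[
g(\theta_1,\theta_2;a,b)=\sum_{a',b'}r(a,b;a',b')
\big(e^{(\theta_2-\theta_1)\cdot(\phi(b')-\phi(b))}-1\big).
\]
Integrating (C) against $\pi_{\vartheta+\theta_1}\otimes
\pi_{\vartheta+\theta_2}$ gives
\begin{equation}\label{ons}
(\pi_{\vartheta+\theta_1}\otimes\pi_{\vartheta+\theta_2})
\big(g(\theta_1,\theta_2;\cdot)\big)
=\Pi(\vartheta+\theta_2)-\Pi(\vartheta+\theta_1).
\end{equation}
Differentiating at $\theta_2=\theta_1$ shows that the stationary flux of
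$\phi$ is $J(m)=\nabla\Pi(\theta(m))$. This is the Onsager relation of
\cite{TV2}.

\subsection{Normal modes}

The matrix $J'(0)$ is symmetric, so after a rotation of $\phi$
\[
J^\alpha(m)=J^\alpha(0)+c_\alpha m_\alpha
+\sum_{\beta,\gamma}G^\alpha_{\beta\gamma}m_\beta m_\gamma+O(|m|^3),
\qquad G^\alpha_{\beta\gamma}=G^\alpha_{\gamma\beta}.
\]
The equilibrium is \emph{strictly hyperbolic} if the speeds $c_\alpha$ are
distinct. We call $\alpha$ a \emph{sound mode} if
$G^\alpha_{\alpha\alpha}\ne0$, which is genuine nonlinearity, and put
$z_\alpha=3/2$. We call $\alpha$ a \emph{heat mode} if
$G^\alpha_{\alpha\alpha}=0$ and $\{\beta:G^\alpha_{\beta\beta}\ne0\}$ is a
nonempty set of sound modes, and put $z_\alpha=5/3$. For
$k\in(2\pi/n)\Z$ let
\[
\varphi_{\alpha k}=n^{-1/2}\sum_{x\in\T^n}e^{ikx}\phi^\alpha(\omega_x),
\]
and let $\varphi_{\alpha k}(t)$ be its value at time $t$.

\section{Lifetime of a perturbation}

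\subsection{Formal computation}

The linearized Euler equations give
$\varphi_{\alpha k}(t)=e^{ic_\alpha kt}\varphi_{\alpha k}(0)$. Over one
wavelength the density fluctuates by $|k|^{1/2}$. For a sound mode this changes
the speed by the same order, and the wave is deformed in time $|k|^{-3/2}$.

The current of a heat mode contains the energy of a sound mode. This energy
crosses one wavelength in time $|k|^{-1}$, and only sound waves with wave
numbers up to $|k|^{2/3}$ survive that long. The resulting damping rate is
$k^2\cdot|k|^{2/3}\cdot|k|^{-1}=|k|^{5/3}$. These arguments are not used in
the proof.

\subsection{The main result}

\begin{theorem*}
Assume (A)--(C). Suppose that the equilibrium is strictly hyperbolic and that
each mode is a sound mode or a heat mode. For every $\varepsilon>0$ there is a
constant $C$ such that for all $n$, all $\alpha$ and all $k\in(2\pi/n)\Z$ with
$0<|k|\le\pi$,
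\begin{equation}\label{surv}
\E\big|e^{-ic_\alpha kt}\varphi_{\alpha k}(t)-\varphi_{\alpha k}(0)\big|^2
\le Cn^\varepsilon\,t\,|k|^{z_\alpha}\qquad(1\le t\le n),
\end{equation}
and, for every function $U$ of the initial configuration,
\begin{equation}\label{decay}
\int_0^n\big|\E[U\,\varphi_{\alpha k}(t)]\big|^2dt
\le Cn^\varepsilon\,|k|^{-z_\alpha}\|U\|^2 .
\end{equation}
\end{theorem*}

Let $I_\alpha(t)$ be the net amount of $\phi^\alpha$ which, during $[0,t]$,
passes an observer whose position at time $s$ is
$\lfloor c_\alpha s\rfloor+\frac12$.

\begin{corollary*}
Fix $a>0$. Under the conditions of the Theorem, as $n\to\infty$ with
$n^a\le t\le n^{1/2}$,
\[
\Var\,I_\alpha(t)\le t^{1/z_\alpha+o(1)},\qquad
\frac1t\int_0^t\Var\,I_\alpha(s)\,ds=t^{1/z_\alpha+o(1)}.
\]
\end{corollary*}

\noindent\textbf{Remarks.}

\noindent1. Let $n$ be a large power of $1/|k|$. By (\ref{surv}), the
structure function
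$\E[\overline{\varphi_{\alpha k}(0)}\varphi_{\alpha k}(t)]$ is
$e^{ic_\alpha kt}+o(1)$ for $t\le|k|^{-z_\alpha+\delta}$. By (\ref{decay}), its
modulus exceeds a fixed positive number only on a set of times in $[0,n]$ of
measure at most $|k|^{-z_\alpha-\delta}$. Thus neither exponent can be
changed.

\noindent2. A local equilibrium with a perturbation of width $\ell$ and height
$\ell^{-1/2}$ has a density $U$ with $\|U\|=O(1)$. So the Theorem also gives
the lifetime of the perturbations of \cite{V} at the threshold $b=1/2$.

\noindent3. An example is the two-lane exclusion process. A particle in lane
$i$ jumps to the right, if that site is empty, at rate $b_i+\gamma j/2$, where
$j$ is the number of particles on the two parallel sites of the other lane and
$b_1,b_2,\gamma>0$. Here $R=b_1\zeta^1+b_2\zeta^2+\gamma\zeta^1\zeta^2$. Both
the case of two sound modes and that of a sound and a heat mode occur
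\cite{PSS}.

\noindent4. We determine exponents only. We do not identify the scaling
functions, and we do not prove the nonlinear Burgers limit for all $b<1/2$.

\section{Proof}

\subsection{Preparatory computations}

We may assume that $n$ is large. We write $X\prec Y$ if
$X\le C_\varepsilon n^\varepsilon Y$ for every $\varepsilon>0$, uniformly in
the wave numbers, scales and functions involved. Put
\[
D=2\lceil\log^2n\rceil,\qquad\eta=D^{-3},\qquad
\Lambda=\{p\in(2\pi/n)\Z:|p|\le\eta\}.
\]
Fixed powers of $D$ and sums over dyadic scales are absorbed by $\prec$. The
Dirichlet form is $\cE(F)=-\mathrm{Re}\,\E[\bar FLF]$, and
$\cE_\lambda(F)=\lambda\|F\|^2+\cE(F)$. Always $1/n\le\lambda\le1$.

We use polynomials of degree $O(D)$ in commuting variables $X_{\alpha p}$,
$p\in\Lambda$. The factor $X_{\alpha p}$ has \emph{type} $\alpha$ and
\emph{momentum} $p$. The scalar product, antilinear in the first argument, is
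that of Fock space: $\|1\|=1$, and
$\partial_{\alpha p}=\partial/\partial X_{\alpha p}$ is the adjoint of
multiplication by $X_{\alpha p}$. Distinct monomials are orthogonal. The
\emph{total momentum} of a monomial is the sum of its momenta. Its
\emph{level} $h$ is the maximum of $1/n$ and their absolute values. A function
$W\ge0$ of the monomial acts as a diagonal operator, and we write
\[
\|K\|_W^2=\la K,WK\ra .
\]
A polynomial is \emph{short} if its degree is at most $M\log n$. A statement
about short polynomials is meant for every fixed $M$, with constants depending
on $M$.

Let $a^\alpha_x=n^{-1/2}\sum_{p\in\Lambda}e^{ipx}\partial_{\alpha p}$. If
$\deg K\le D$ and all factors of type $\alpha$ in $K$ have $|p|\le\kappa$,
where $\kappa\ge1/n$, then
\begin{equation}\label{ann}
\begin{gathered}
\sum_x\|a^\alpha_xK\|^2\le D\|K\|^2,\qquad
\|a^\alpha_xK\|^2\le CD\kappa\|K\|^2,\\
\sum_x\|(a^\alpha_{x+1}-a^\alpha_x)K\|^2\le D\kappa^2\|K\|^2 .
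\end{gathered}
\end{equation}
These follow from $\sum_p\|\partial_{\alpha p}K\|^2\le D\|K\|^2$.

Define $A_0=\sum ic_\alpha p\,X_{\alpha p}\partial_{\alpha p}$ and
\[
A=n^{-1/2}\sum ip\,G^\alpha_{\beta\gamma}
\big(X_{\beta q}X_{\gamma,p-q}\,\partial_{\alpha p}
+X_{\alpha p}\,\partial_{\beta q}\partial_{\gamma,p-q}\big),
\]
where the sum is over all types and over $p,q,p-q\in\Lambda$. Both operators
are skew-symmetric and preserve total momentum. We call the two kinds of
terms in $A$ \emph{branchings} and \emph{mergers}. A \emph{part} of $A$ is
obtained by restricting the set of $(\alpha,\beta,\gamma,p)$, separately for
the two kinds. The part in which all three types equal $\beta$ is $B_\beta$.

A given monomial can be produced by a branching or a merger from a given
choice of its factors, and there are at most $CD^2$ such choices. By the
Schwarz inequality, a part $A'$ consisting of branchings satisfies
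\begin{equation}\label{br}
\|A'K\|_W^2\prec\|K\|_{W'}^2,\qquad
W'(\bm)=\max\ \frac{p^2}n\sum_qW(\text{result}),
\end{equation}
where the maximum is over the $(\alpha,\beta,\gamma,p)$ of $A'$ which can act
on the monomial $\bm$. Next let $A'$ consist of mergers with given types, and
let the factors of type $\gamma$ in $K$ have momenta bounded by
$\kappa\ge1/n$. Then
\begin{equation}\label{me}
\|A'K\|_W^2\prec\kappa\,\|K\|^2\max\ p^2W(\text{result}),
\end{equation}
because $\sum_p\|n^{-1/2}\sum_q\partial_{\beta q}\partial_{\gamma,p-q}K\|^2
=\sum_x\|a^\beta_xa^\gamma_xK\|^2\prec\kappa\|K\|^2$.

A branching at level $h$ has a result of level at least $|q|\vee(h/2)$. A
merger has a result of level at least $|p|$, and $|p|\le2h$. Splitting $K$ into
dyadic levels, we get for every part $A'$, every $h_0\ge0$ and
$3/2\le s\le2$
\begin{equation}\label{crude}
\|A'K\|^2_{(h\vee h_0)^{-s}}\prec\|K\|^2_{h^2(h\vee h_0)^{1-s}} .
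\end{equation}

\subsection{Replacing the generator}

Complete $1,\phi^1,\dots,\phi^N$ to a real orthonormal basis of $L^2(\pi)$.
We call $\phi^1,\dots,\phi^N$ \emph{slow} and the added functions
\emph{fast}. Products of slow and fast functions at distinct sites form an
orthonormal basis of the functions of $\omega$. The number of factors is the
\emph{order} of the product. The \emph{weight} of a set of coefficients in this
basis is the sum of their squared moduli.

Let $\psi(m)=\pi_{\theta(m)}/\pi=1+m\cdot\phi+O(|m|^2)$. Since
$\pi(\psi(m))=1$ and $\pi(\phi\,\psi(m))=m$, the Taylor coefficients of
$\psi$ of degree at least two are combinations of fast functions. Put
$\Psi_m=\prod_x\psi(m_x)(\omega_x)$. Define $\iota K$ by substituting
$n^{-1/2}\sum_xe^{ipx}\partial/\partial m^\alpha_x$ for $X_{\alpha p}$ in $K$
and applying the result to $\Psi_m$ at $m=0$. Then
$\iota X_{\alpha p}=\varphi_{\alpha p}$, and $\iota K$ has order at most
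$\deg K$.

\begin{lemma}\label{emb}
Let $K,K'$ have degree at most $D$ and levels at most
$\kappa,\kappa'\in[1/n,\eta]$. Then
\begin{align}
|\E[\overline{\iota K'}\,\iota K]-\la K',K\ra|
&\le CD^2\sqrt{\kappa\kappa'}\,\|K'\|\|K\|,\label{e1}\\
|\E[\overline{\iota K'}\,L\iota K]-\la K',(A_0+A)K\ra|
&\prec\kappa\kappa'\|K'\|\|K\|.\label{e2}
\end{align}
Moreover $\|L\iota K\|\prec\kappa\|K\|$, and $L\iota K$ has order at most
$\deg K+1$.
\end{lemma}

\begin{proof}
For $m_x=n^{-1/2}\sum_{p\in\Lambda}\hat m_pe^{ipx}$ let
$e_m=\exp\sum\hat m_{\alpha p}X_{\alpha p}$. As power series,
\[
\iota e_m=\Psi_m,\qquad a_xe_m=m_xe_m,\qquad
\la e_{\bar m'},e_m\ra=\exp\sum_xm'_x\cdot m_x .
\]
A sesquilinear form $\mathcal B$ is determined by its generating function
$\mathcal B(e_{\bar m'},e_m)$. Multiplying this by monomials $u(m')v(m)$ gives
the form $\mathcal B(u(a)K',v(a)K)$.

We have $\log\pi(\psi(m')\psi(m))=m'\cdot m+\rho(m',m)$, where every term of
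the analytic function $\rho$ has degree at least two in each argument. By
(\ref{ann}), multiplying a generating function by $\sum_x\rho(m'_x,m_x)$
multiplies the norm of the form, on the polynomials considered, by at most
$CD^2\sqrt{\kappa\kappa'}\le C/D$. Summing the exponential series gives
(\ref{e1}). In particular $\|\iota K\|\le2\|K\|$.

Write $\theta_x=\theta(m_x)$ and $P(m',m)=\Pi(\theta(m')+\theta(m))$. We have
\begin{equation}\label{LPsi}
L\Psi_m=\Psi_m\sum_xg(\theta_x,\theta_{x+1};\omega_x,\omega_{x+1}).
\end{equation}
Since $g$ vanishes when $\theta_1=\theta_2$, (\ref{ons}) gives
\[
\frac{\E[\Psi_{m'}L\Psi_m]}{\E[\Psi_{m'}\Psi_m]}
=\sum_x\big\{P(m'_x,m_{x+1})-P(m'_x,m_x)
+(m'_{x+1}-m'_x)\cdot S_x(m_{x+1}-m_x)\big\},
\]
where $S_x$ is a fixed analytic matrix function of
$m'_x,m'_{x+1},m_x,m_{x+1}$. By (\ref{ann}) the last term contributes at most
$CD\kappa\kappa'\|K'\|\|K\|$.

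Terms of $P$ which depend on only one argument contribute nothing. A term
$u(m')v(m)$ with degrees $d',d\ge1$ contributes
\[
\sum_p(e^{ip}-1)\,\E[\overline{\iota u_pK'}\,\iota v_pK],\qquad
v_p=n^{-1/2}\sum_xe^{-ipx}v(a_x),
\]
with $u_p$ defined in the same way. Only $|p|\le D(\kappa\wedge\kappa')$
occurs. By Parseval's identity and (\ref{ann}), the contribution is at most
\[
CD^2(\kappa\wedge\kappa')(CD\kappa')^{(d'-1)/2}(CD\kappa)^{(d-1)/2}
\|K'\|\|K\| .
\]
As $P$ is analytic and $D\eta\to0$, the terms with $d+d'\ge4$ add up to an
error of the size allowed in (\ref{e2}). In the other terms we may, with the
same error, replace $e^{ip}-1$ by $ip$ and remove $\iota$ by (\ref{e1}). The
part of $P$ linear in $m$ is $J(m')\cdot m$, and $P$ is symmetric. So these
terms are
\[
\sum c_\alpha m'_\alpha m_\alpha+\sum G^\alpha_{\beta\gamma}
(m'_\beta m'_\gamma m_\alpha+m'_\alpha m_\beta m_\gamma),
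\]
and they give $A_0+A$.

Finally, subtract the telescoping terms $\Pi(\theta_{x+1})-\Pi(\theta_x)$ from
$g$ in (\ref{LPsi}). This gives $L\iota K=\sum_xF_x$, where by (\ref{ons})
$F_x$ has mean zero given the spins outside $\{x,x+1\}$. For fixed
$\omega_x,\omega_{x+1}$ the modified $g$ is analytic and vanishes when
$m_x=m_{x+1}$. Hence $F_x$ has order at most $\deg K+1$, and
$\sum_x\|F_x\|^2\le CD\kappa^2\|K\|^2$ by (\ref{ann}). A basis product occurs
in at most $2(D+1)$ of the $F_x$, which proves the last assertion.
\end{proof}

\begin{lemma}\label{transfer}
If $\cE_\lambda(F)\le1$, there is a polynomial $f$ with
$\|f\|_{\lambda+h^2}\prec1$ such that for every short $K$ of total momentum
$k$
\[
|\E[\bar FL\iota K]-\la f,(A_0+A)K\ra|
+|k|\,|\E[\bar F\iota K]-\la f,K\ra|\prec\|K\|_{h^2}.
\]
\end{lemma}

\begin{proof}
Let $F_d(\bx)$ be the array of coefficients of $F$ of order $d$ at the distinct
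sites $\bx=(x_1,\dots,x_d)$. Sums over $\bx$ carry the factor $1/d!$. Let
$F^{x,y}$ be $F$ with two spins exchanged. By (B) with $l=2$ and a path
argument, $\sum_x\|F^{x,x+y}-F\|^2\le Cy^2\cE(F)$. Hence
\begin{equation}\label{move}
\sum_{d,\bx,i}|F_d(\bx+ye_i)-F_d(\bx)|^2\le Cy^2\cE(F),
\end{equation}
where only terms with both coefficients defined are included.

\emph{Step 1: the slow coefficients.} For $d\le D$ and arbitrary $\bx$, let
$\tilde F_d(\bx)$ be the mean of $F_d(\bx+\mathbf u)$. Here the $u_i$ are
independent uniform integers in $[-D^3,D^3]$, conditioned on the resulting
sites being distinct. The conditioning has probability $1-O(1/D)$, so
$\|\tilde F_d\|^2\le2\|F_d\|^2$. We claim that
\begin{equation}\label{ext}
\sum_{d\le D}\Big(\sum_{\bx,i}|\tilde F_d(\bx+e_i)-\tilde F_d(\bx)|^2
+\sum_{\bx\text{ distinct}}|\tilde F_d(\bx)-F_d(\bx)|^2\Big)\prec1 .
\end{equation}
Each difference is a mean of $F_d(\mathbf y)-F_d(\mathbf y')$, with
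$\mathbf y,\mathbf y'$ near $\bx$. Take a third sample $\mathbf y''$ around
$\bx$, conditioned also to avoid the sites of $\mathbf y$ and $\mathbf y'$. Pass
from $\mathbf y$ to $\mathbf y''$, and then to $\mathbf y'$, one coordinate at
a time. All intermediate sites are distinct. Apply the Schwarz inequality,
drop the conditioning at the cost of a constant, and sum over $\bx$ with the
displacements fixed. Then (\ref{move}) gives (\ref{ext}).

Let
\[
f=\sum_{d\le D}\sum_{\bx}\sum_{\alpha_1,\dots,\alpha_d\le N}
\tilde F_d^{\alpha_1\dots\alpha_d}(\bx)\prod_i(a^{\alpha_i}_{x_i})^*1 .
\]
Its kernels are the slow entries of $\tilde F_d$, with frequencies outside
$\Lambda^d$ removed. By (\ref{ext}) the removed part has squared norm
$\prec\eta^{-2}\prec1$, and $\|f\|_{\lambda+h^2}\prec1$. The purely slow
coefficients of $\iota f$ are the values of these kernels at distinct sites.
Thus the purely slow coefficients of $F'=F-\iota f$ of order at most $D$ have
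weight $\prec1$. By Lemma \ref{emb} and skew-symmetry,
$\cE_\lambda(F')\prec1$.

\emph{Step 2: a relation for fast functions.} Call a function on $\Omega^l$
\emph{null} if its conditional mean given the sum of $\zeta$ vanishes. We claim
that for some $l$, every fast function of $\omega_1$ is a null function plus a
combination of products of order at least two.

Fast functions have the form $t(a)/\pi(a)$ with
$\sum_at(a)(1,\zeta(a))=0$, and the space of such $t$ is spanned by integer
vectors. For an integer vector, choose configurations $\xi,\xi'$ in which $a$
occurs $t(a)^+$ and $t(a)^-$ times. They have the same length and the same sum
of $\zeta$. Hence $1_\xi/\pi(\xi)-1_{\xi'}/\pi(\xi')$ is null. Moving a
one-site function to another site changes it by a null function. Up to such
changes, the first-order part of the function just constructed is
$t(\omega_1)/\pi(\omega_1)$. This proves the claim.

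\emph{Step 3: the fast coefficients.} Let $w_d$ be the weight of all
coefficients of $F'$ of order at most $d$. Let $w_d^*$ be the weight of those
among them with two sites at distance less than $l$. Moving one of these two
sites by $y\le D^4$, averaging over the admissible $y$ and using (\ref{move})
gives
\[
w_d^*\le CD^{-2}w_d+CD^{10}\cE(F').
\]
Consider a product with a fast factor at $x$. Either it has another factor in
$[x,x+l)$, or we can use Step 2 in this interval. By (B), the conditional
variances of $F'$, given the spins outside the interval and the sum of $\zeta$
inside, have expectations which add up over $x$ to at most $C\cE(F')$. By
Bessel's inequality this bounds the contribution of the null functions.
Therefore, for $d\le D$,
\[
w_d\le C_\varepsilon n^\varepsilon+CDw^*_{d+l}
\le C'_\varepsilon n^\varepsilon+\tfrac12w_{d+l}.
\]
We iterate $\lfloor D/(3l)\rfloor$ times. Since $\|F'\|^2\prec n$, this gives
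$w_{D/2+1}\prec1$.

By Lemma \ref{emb} we now have $|\E[\bar F'L\iota K]|\prec\|K\|_{h^2}$ and
$|\E[\bar F'\iota K]|\prec\|K\|$. For $\iota f$ we use (\ref{e1}) and
(\ref{e2}) on dyadic levels. By translation invariance only the part of $f$ of
total momentum $k$ contributes. On that part and on $K$ we have $|k|\le Dh$,
and the lemma follows.
\end{proof}

\subsection{The test function}

\begin{lemma}\label{clock}
Let $\beta$ be a sound mode and fix $\delta>0$. Let $p\in\Lambda$,
$\kappa<|p|\le2\kappa$ and $n^\delta\le\ell\le n^{-\delta}/\kappa$. There is a
short even polynomial $Z_p$ of total momentum $p$, in the variables of type
$\beta$, with the following properties. Each of its monomials has at most
$C(\delta)$ factors with momentum in $[-2\kappa,2\kappa]$. For $y\ge1/n$ and
$y\ge1/\ell$, respectively,
\begin{equation}\label{Z1}
\sum_{|q|\le y}\|\partial_{\beta q}Z_p\|^2\prec\ell^2y,\qquad
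\sum_{|q|\ge y}\|\partial_{\beta q}Z_p\|^2\prec\ell(\ell y)^{-3/2}.
\end{equation}
The linear part of $B_\beta Z_p$ is $ipX_{\beta p}$, and for $3/2\le s\le2$
\begin{equation}\label{Z2}
\|B_\beta Z_p-ipX_{\beta p}\|^2_{h^{-s}}\prec\ell^{-1/2}+\ell\kappa^{3-s}.
\end{equation}
\end{lemma}

\begin{proof}
We omit $\beta$ and normalize $G^\beta_{\beta\beta}=1$. A quantity is
\emph{negligible} if it is smaller than every power of $1/n$.

\emph{Step 1: Gaussian representation.} Let $w$ be white noise on the circle
$\R/n\Z$, with coefficients $\hat w_q=n^{-1/2}\int e^{iqx}w(x)dx$. The
subscript $\Lambda$ denotes projection onto frequencies in $\Lambda$. Identify
monomials in the $X_q$ with Wick monomials in the $\hat w_q$. This is an
isometry, and multiplication by $\hat w_q$ becomes $X_q+\partial_{-q}$. We have
\[
B=n^{-1/2}\sum iq\,\hat w_{q'}\hat w_{q-q'}\,\partial_q .
\]
Indeed, after expanding and symmetrizing, the terms with one and two
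derivatives are the branchings and mergers. The terms with three derivatives
cancel, since their momenta add up to zero. So $B$ is differentiation along
the vector field $-\partial_x(w_\Lambda^2)_\Lambda$. As $B$ is
skew-symmetric, this field preserves the Gaussian measure.

Let $w'$ be an independent copy of $w$. The fields $u=w+w'$ and $v=w-w'$ are
independent. Let $\sT$ be conditional expectation given $w_\Lambda$. For a
square integrable function $\Phi$ of $u$, the component of $\sT\Phi$ of degree
$d$ has norm at most $2^{-d/2}\|\Phi\|$. Integration by parts in $w'$ gives
\begin{equation}\label{wick}
\sT(\hat v_q\Phi)=(\hat w_q-\partial_{-q})\sT\Phi=X_q\sT\Phi
\qquad(q\in\Lambda).
\end{equation}

\emph{Step 2: a variational problem.} Let $\varrho$ be the $D$-fold
convolution power of the uniform density on $[-\pi/\eta,\pi/\eta]$. It is
supported in $[-a,a]$ with $a\prec1$. Its Fourier transform is bounded by
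$(\pi|q|/\eta)^{-D}$, and has no zero in $(2\pi/n)\Z$ because $\pi$ is
irrational. Put $\xi=\varrho*u$, $H(x)=\sqrt\ell\,(2+\cos px)$ and
\[
M(u)=\max_\cO\Big\{\int_\cO\xi-\sum_{x\in\partial\cO}H(x)\Big\},
\qquad\chi=\sT M .
\]
The maximum is over finite unions of arcs, including the empty set and the
circle. From now on $\cO$ denotes a maximizer, and its boundary points are
called \emph{walls}. There are at most $\int|\xi|$ walls, so events of
negligible probability can be ignored in the moment bounds below.

The function $M$ is convex with subgradient $\varrho*1_\cO$. It is almost
surely differentiable in each Fourier direction. Hence $\varrho*1_\cO$, and
with it $\cO$, is almost surely unique. Put $\epsilon_x=1$ at right endpoints
and $\epsilon_x=-1$ at left endpoints. Optimality gives
\begin{equation}\label{crit}
\epsilon_x\xi(x)=H'(x)\qquad(x\in\partial\cO).
\end{equation}
Passing to complements shows that $M-\frac12\int u$ is even in $u$.

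\emph{Step 3: the walls.} Let $N_I$ be the number of walls in an arc $I$.

(a) Outside an event of negligible probability, $|u_\Lambda|\le\log n$ and
$|\int_Iu|\le(1+|I|^{1/2})\log n$ for all arcs. The latter bound then holds for
$\xi$, and $|\int_I(\xi-u)|\prec1$. Between consecutive walls
$|\int\xi|\ge2\sqrt\ell$, since otherwise both could be removed. Thus walls are
at least $\ell_1=\ell/\log^2n$ apart.

(b) If $I$ contains one arc with $\int\xi>6\sqrt\ell$ and another with
$\int\xi<-6\sqrt\ell$, it contains a wall. For $|I|=\ell$ this has probability
bounded below. Since $|p|\ell\to0$,
\begin{equation}\label{dens}
\E\sum_{x\in\partial\cO}\sin^2px\ge cn/\ell .
\end{equation}

(c) Enlarge $I$ by $\ell\log^2n$ on each side, and let $\cO'$ be a maximizer on
the enlarged arc, with no cost at its ends. Outside an event of negligible
probability, each added piece contains an arc $I'$ with
$\int_{I'}\xi>12\sqrt\ell$. By optimality the integrals over
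$I'\setminus\cO$ and $I'\setminus\cO'$ are at most $6\sqrt\ell$. So $\cO$ and
$\cO'$ are not complementary in $I'$, and they agree near some point of $I'$.
Exchanging them between two such points, one on each side of $I$, preserves the
sum of their values. By uniqueness $\cO=\cO'$ on $I$.

Thus, up to negligible probability, $\cO\cap I$ is determined by the noise
within distance $2\ell\log^2n$ of $I$. Together with (a), this gives for every
deterministic function $|\gamma|\le1$
\begin{equation}\label{var}
\Var\int_\cO\gamma\prec n\ell,\qquad
\Var\sum_{x\in\partial\cO}\gamma(x)\prec n/\ell .
\end{equation}

(d) We claim that
\begin{equation}\label{wedge}
\|\sT N_I\|^2\prec(|I|/\ell)^{3/2}\qquad(1\le|I|\le\ell).
\end{equation}
The left side is at most $\E[N_IN_I']$, where $N_I'$ is computed from
$u'=w+w''$ with a third independent noise $w''$. By (a) both counts are
$\prec1$, and we may assume $|I|\le\ell_1/2$. Fix $x_0\in I$ and let $V,V'$ be
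the primitives of $u,u'$ which vanish at $x_0$. A wall can be moved by any
distance below $\ell_1$. Therefore, if both counts are positive, there are
signs $\epsilon,\epsilon'$ and a deterministic $b\prec|I|^{1/2}$ with
\[
\max\{\epsilon V(x),\epsilon'V'(x)\}\le b+H(x)-H(x_0)
\qquad(|x-x_0|\le\ell_1/2).
\]
The Brownian motions $\epsilon V,\epsilon'V'$ have correlation $\pm1/2$. Omit
$H$ for the moment. After a linear change of coordinates, the event says that
a planar Brownian motion, started at distance $O(b)$ from the apex, stays in a
wedge of angle $2\pi/3$ or $\pi/3$. The exit time from a wedge of angle
$\vartheta$ has moments of all orders below $\pi/(2\vartheta)$ \cite{Spi}. By
scaling, each of the two independent sides of $x_0$ contributes a probability
$\prec(b^2/\ell_1)^{3/4}$. The shift by $H$ has bounded Cameron--Martin norm,
as $\ell_1\sup|H'|^2\le1$. Its density therefore has bounded moments of every
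fixed order, and H\"older's inequality gives (\ref{wedge}).

\emph{Step 4: the action of $B$.} The derivative of $M$ along the Burgers
field of $w'_\Lambda$ has conditional mean zero given $w$. We subtract it and
use $w_\Lambda^2-(w'_\Lambda)^2=u_\Lambda v_\Lambda$. Up to an error of
negligible norm,
\[
B\chi=-\sT\sum_{x\in\partial\cO}\epsilon_x\,
\big(\varrho*(u_\Lambda v_\Lambda)\big)(x).
\]
Inside the convolution write
$v_\Lambda(y)=v_\Lambda(x)+\int_x^y\partial v_\Lambda$. The difference
$\varrho*u_\Lambda-\xi$ is negligible. By (\ref{crit}) the sum becomes
$\int v_\Lambda\,d\Theta+\int\Gamma\,\partial v_\Lambda$, where
\[
\Theta=\sum_{x\in\partial\cO}H'(x)\delta_x,\qquad
|\Gamma(y)|\le\|u_\Lambda\|_\infty N_{[y-a,y+a]},
\]
and both $\Theta$ and $\Gamma$ are functions of $u$. For a measure or function
write $\Theta_q=n^{-1/2}\int e^{-iqx}d\Theta$. By (\ref{wick}), again up to a
negligible error,
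\begin{equation}\label{Bchi}
B\chi=-\sum_{q\in\Lambda}X_q\sT\Theta_q
+\sum_{q\in\Lambda}iq\,X_q\sT\Gamma_q .
\end{equation}
From (\ref{dens}), applied to the imaginary part of $\Theta_p$, and from
(\ref{var}) and (\ref{wedge}),
\begin{equation}\label{sizes}
|\E\Theta_p|\ge c|p|\sqrt{n/\ell},\qquad\Var\,\Theta_q\prec p^2,\qquad
\sum_q\|\sT\Gamma_q\|^2\prec n\ell^{-3/2}.
\end{equation}

\emph{Step 5: truncation and normalization.} Discarding the degrees above
$C\log n$ changes $\chi$ and $B\chi$ by at most $n^{-10}$ in norm, by Step 1.
We have $\partial_q\chi=\hat\varrho(q)\sT(1_\cO)_q$, with $|\hat\varrho|\le1$.
By (c), up to a negligible error the chaos kernels of $\E[1_\cO(x)|w]$ are
supported in an arc of length $CD\ell$. On functions with such support, the
projection onto frequencies $|q|\le2\kappa$ has squared norm at most
$CD\ell\kappa$. So the part of $\sT1_\cO(x)$ of degree at most $D$ with at
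least $j$ such factors has squared norm at most $(CD^2\ell\kappa)^j$, plus a
negligible term. Since $\ell\kappa\le n^{-\delta}$, we may also discard from
$\chi$ the monomials with more than $C(\delta)$ such factors, with the same
accuracy.

Let $\chi_p$ be the part of total momentum $p$ of what remains. It is even,
because $p\ne0$. By (\ref{Bchi}) and (\ref{sizes}), the linear part of
$B\chi_p$ is $\tau X_p$ with $|\tau|\ge c'|p|\sqrt{n/\ell}$. Put
$Z_p=(ip/\tau)\chi_p$. All monomials in $BZ_p$ have level at least $\kappa/D$.
Hence the left side of (\ref{Z2}) is
\[
\prec\frac\ell n\Big(p^2\sum_q(|q|\vee\kappa)^{-s}+n\ell^{-3/2}\Big)
\prec\ell\kappa^{3-s}+\ell^{-1/2}.
\]

Since $\partial_qZ_p$ has no constant term, (\ref{var}) gives
$\|\partial_qZ_p\|^2\prec\ell^2/n$. This is the first bound in (\ref{Z1}). For
the second, note that $|q|\,|\sT(1_\cO)_q|=|\Xi_q|$ for the measure
$\Xi=\sT\sum\epsilon_x\delta_x$. If the circle is divided into arcs $I$ of
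length comparable to $1/y$, then
\[
\sum_{|q|\le2y}|\Xi_q|^2\le Cy\sum_I|\Xi|(I)^2 .
\]
This is dual to the bound $\sum_I\sup_I|P|^2\le Cy\int|P|^2$ for trigonometric
polynomials with frequencies up to $2y$. By (\ref{wedge}) we get
$\sum_{y\le|q|\le2y}\|\partial_q\chi\|^2\prec n(\ell y)^{-3/2}$, and summing
over dyadic scales completes the proof.
\end{proof}

We shall multiply $Z_p$ by slowly varying polynomials.

\begin{lemma}\label{prod}
In the setting of Lemma \ref{clock}, let $Y_p$, $\kappa<|p|\le2\kappa$, be
short polynomials of level at most $2\kappa$ with $\sum_p\|Y_p\|^2\le1$. Put
\[
K=\sum_pZ_pY_p,\qquad K_\gamma=\sum_pip\,X_{\gamma p}Y_p .
\]
For $0\le\theta\le2$, $3/2\le s\le2$ and every part $A'$ of $A$,
\begin{align}
\|K\|^2_{h^\theta}&\prec\ell^{1-\theta}+\ell^{-1/2},\label{p1}\\
\Big\|A'K-\sum_p(A'Z_p)Y_p\Big\|^2_{h^{-s}}
&\prec\kappa^{2-s}(\kappa\ell)^{1/2},\label{p2}\\
\|B_\beta K-K_\beta\|^2_{h^{-s}}
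&\prec\ell^{-1/2}+\kappa^{2-s}(\kappa\ell)^{1/2}.\label{p3}
\end{align}
Fix $C'\ge2$. If $A'$ consists of the mergers of two factors of type $\beta$
into a factor of another type with momentum in $[-C'\kappa,C'\kappa]$, then
\begin{equation}\label{p4}
\Big\|A'K-\sum_{\gamma\ne\beta}
\frac{G^\gamma_{\beta\beta}}{G^\beta_{\beta\beta}}K_\gamma\Big\|^2_{h^{-s}}
\prec\kappa^{2-s}(\kappa\ell)^{1/3}.
\end{equation}
\end{lemma}

\begin{proof}
Consider factorizations $\bm\bm'$ of a monomial in which $\bm$ has boundedly
many factors with $|q|\le2\kappa$, and $\bm'$ has at most two factors with
$|q|>2\kappa$. There are at most $D^C$ of them, and
$\|\bm\bm'\|\le D^C\|\bm\|\|\bm'\|$. All products below have this form, and the
total momentum of $\bm$ determines $p$. So, up to $\prec$, we may treat their
terms as orthogonal and their norms as multiplicative. Then (\ref{p1}) follows
from (\ref{Z1}).

The difference in (\ref{p2}) consists of $\sum Z_pA'Y_p$ and of the mergers
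which remove one factor from $Z_p$ and one from $Y_p$. By (\ref{crude}) the
first sum contributes $\ell\kappa^{3-s}$. For a fixed removed factor
$X_{\gamma q'}$ of $Y_p$, the second has the form
$n^{-1/2}\sum_pV_p\,\partial_{\gamma q'}Y_p$, where
\[
\|V_p\|^2_{h^{-s}}\prec\sum_q|q+q'|^{2-s}\|\partial_{\beta q}Z_p\|^2
\prec\ell^{s-1}.
\]
There are $O(n\kappa)$ values of $q'$, so by the Schwarz inequality these
mergers contribute $\kappa\ell^{s-1}$. Both contributions are at most
$\kappa^{2-s}(\kappa\ell)^{1/2}$. This proves (\ref{p2}), and with (\ref{Z2})
also (\ref{p3}).

For (\ref{p4}) it remains to compute $A'Z_p$. The quadratic part of $Z_p$ is
mapped to $ipX_{\beta p}$ by the mergers in $B_\beta$. So it is mapped by $A'$
to $ip\sum_{\gamma\ne\beta}(G^\gamma_{\beta\beta}/G^\beta_{\beta\beta})
X_{\gamma p}$. Now take the terms of higher degree and of level comparable to
$y$, and their results of level comparable to $y'$. Necessarily
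$y'\ge c\kappa/D$. A factor survives the merger, so only monomials with a
factor $|q|\le Cy'$ contribute. By (\ref{Z1}) their squared norm is
\[
\prec\min\{\ell^2y',\ell(\ell y)^{-3/2}\}\le(\ell y')^{1/3}/y .
\]
By (\ref{me}) they contribute
$\kappa^2(y')^{-s}(\ell y')^{1/3}\prec\kappa^{2-s}(\kappa\ell)^{1/3}$.
\end{proof}

\subsection{Estimating the nonresonant terms}

Let $\nu\in\R$ and $T=\lambda+i\nu-L$. Call $F$ \emph{admissible} if
\[
|\E[\bar F\,TU]|^2\le\cE_\lambda(U)\qquad\text{for all }U .
\]
Taking $U=F$ gives $\cE_\lambda(F)\le1$. In this subsection and the next we fix
$0\ne k\in\Lambda$, a frequency $|\nu|\le C_0|k|$ with
$C_0=1+\max|c_\alpha|$, and an admissible $F$. All bounds are uniform in these
choices. Let $f$ be the part of total momentum $k$ of the polynomial in Lemma
\ref{transfer}. Test polynomials $K$ are short and have total momentum $k$.
We write
\[
[K]=|\la f,K\ra|^2,\qquad i\Delta=A_0-i\nu,\qquad
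h_\lambda=h\vee\lambda^{2/3}.
\]
Thus $\Delta=\sum c_\alpha p-\nu$, with the sum over the factors of a monomial.
Lemmas \ref{emb} and \ref{transfer} and admissibility give
\begin{equation}\label{eq}
\|f\|^2_{\lambda+h^2}\prec1,\qquad
[(i\Delta+A)K]\prec\|K\|^2_{\lambda+h^2}.
\end{equation}

We say that $\sigma\in[5/3,2]$ is \emph{valid} if
$[K]\prec\|K\|^2_{h_\lambda^{-\sigma}}$ for all test polynomials. By
(\ref{eq}), $\sigma=2$ is valid. If $\sigma$ is valid, then (\ref{eq}) and
(\ref{crude}) give $[\Delta K]\prec\|K\|^2_{h_\lambda^{3-\sigma}}$. Hence
\begin{equation}\label{W}
[K]\prec\|K\|^2_W,\qquad
W=h_\lambda^{-\sigma}\min\{1,h_\lambda^3/\Delta^2\}.
\end{equation}

We compute the sum in (\ref{br}) for this weight. Split it according to the
dyadic size $y$ of $h_\lambda$ after the branching. Note that $y\ge c|p|$ and
$y^{3/2}\ge c/n$. If the two new types are different, $\Delta$ is an affine
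function of $q$ with nonzero slope. Each $y$ then contributes at most
$Cp^2y^{3/2-\sigma}$, so
\begin{equation}\label{mixed}
\frac{p^2}n\sum_qW\prec|p|^{7/2-\sigma}.
\end{equation}
If the new types are equal, each $y$ contributes at most
$Cp^2y^{1-\sigma}\min\{1,y^3/\Delta^2\}$. The sum is always
$\prec|p|^{3-\sigma}$. If moreover $|\Delta|\ge c|p|$ after the branching, then
\begin{equation}\label{equal}
\frac{p^2}n\sum_qW\prec|p|^{e},\qquad e=e(\sigma)=\frac{8-2\sigma}3 .
\end{equation}

Fix a large constant $C_1$, depending only on the speeds, and $C_2\ge1$ with
$C_2|c_\beta-c_\gamma|\ge2C_1$ for all $\beta\ne\gamma$. Given a sound mode
$\beta$ and $\mu\in[\lambda,1]$, write
\begin{equation}\label{split}
A=B_\beta+A^{\rm rest}+A^{\rm soft}+A^{\rm nr}.
\end{equation}
Here $A^{\rm rest}$ contains the terms which remove a factor of type other than
$\beta$. The part $A^{\rm soft}$ contains the mergers of two factors of type
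$\beta$ into another type with $|p|\le C_2\mu$. The remaining terms form
$A^{\rm nr}$.

\begin{lemma}\label{nr}
If $\sigma$ is valid and $|\Delta|\le C_1\mu$ on the monomials of $K$, then
\[
[A^{\rm nr}K]\prec\|K\|^2_{\lambda+h^e+\mu^{3-\sigma}}.
\]
\end{lemma}

\begin{proof}
We use (\ref{W}). Branchings into different types are covered by
(\ref{mixed}), as $7/2-\sigma\ge e$. Branchings into equal types with
$|p|\le C_2\mu$ contribute $\mu^{3-\sigma}$. Every other term changes $\Delta$
by $(c_\gamma-c_\beta)p$ with $\gamma\ne\beta$ and $|p|>C_2\mu$, so its result
has $|\Delta|\ge c|p|$. For branchings we apply (\ref{equal}). For mergers
(\ref{me}) gives the weight $h\,h_\lambda^{3-\sigma}\le h^e+\lambda$.
\end{proof}

\subsection{Improving the exponents}

A \emph{piece} of $f$ is its projection onto a set of short monomials. By
duality, a bound on $[K]$ in terms of the level follows from bounds on the
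norms of the pieces with dyadic levels.

Suppose a nonzero piece $f_*$ has levels in $(\kappa,2\kappa]$, and each of its
monomials has a factor of type $\alpha$ with $\kappa<|p|\le2\kappa$. Let
$\mathcal N$ count these factors. In Lemma \ref{prod} choose
\begin{equation}\label{choice}
Y_p=\frac{\kappa}{ip\|f_*\|}\,\partial_{\alpha p}\mathcal N^{-1}f_* .
\end{equation}
Then $\sum\|Y_p\|^2\le1$ and $K_\alpha=\kappa f_*/\|f_*\|$, so that
\[
[K_\alpha]=\kappa^2\|f_*\|^2 .
\]
We shall take $\ell=\kappa^{-\rho}$ with a fixed $\rho\in(0,1)$. Lemma
\ref{prod} then applies if $\kappa\le n^{-\varepsilon}$, for any fixed
$\varepsilon>0$. For larger $\kappa$, (\ref{eq}) gives
$\|f_*\|^2\prec n^{2\varepsilon}$. Since $\varepsilon$ is arbitrary, these
levels need no further attention.

For a sound mode $\beta$ and $\mu\in[\lambda,1]$, let $\cP_\beta(\mu)$ be the
space of test polynomials whose monomials satisfy two conditions: every factor
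of type other than $\beta$ has $|p|\le\mu$, and
\[
\mu/C_1\le\lambda\vee|\Delta|\le C_1\mu .
\]
Both conditions are preserved by $B_\beta$.

\begin{lemma}\label{sound}
If $\sigma$ is valid, then for $K\in\cP_\beta(\mu)$
\[
[K]\prec\mu^{5/3-\sigma}\|K\|^2_{h_\mu^{-3/2}},\qquad
h_\mu=h\vee\mu^{2/3}.
\]
\end{lemma}

\begin{proof}
Put $Q=\mu^{5/3-\sigma}\ge1$ and $h_0=\mu^{2/3}$. For $K\in\cP_\beta(\mu)$,
validity of $\sigma$ together with (\ref{br}) and (\ref{me}) gives
\[
[A^{\rm rest}K]\prec\mu\|K\|^2,\qquad
[A^{\rm soft}K]\prec\mu^{2-\sigma}\|K\|^2_h .
\]
We have $\mu^{2-\sigma}h\le Qh_\mu^{3/2}$. Also $h^e\le Qh_\mu^{3/2}$, because
$\frac23(e-\frac32)\ge\frac53-\sigma$. Hence (\ref{eq}) and Lemma \ref{nr}
give
\begin{equation}\label{scalar}
[(i\Delta+B_\beta)K]\prec Q\|K\|^2_{h_\mu^{3/2}}.
\end{equation}

Consider the statement
\begin{equation}\label{Ps}
[K]\prec Q\|K\|^2_{h_\mu^{-s}}\qquad(K\in\cP_\beta(\mu)).
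\end{equation}
It holds for $s=2$. Indeed, if $h\ge h_0$ or $\lambda\ge\mu/C_1$ we use the
first bound in (\ref{eq}), and otherwise $|\Delta|\ge\mu/C_1$ and we use
(\ref{W}). Suppose it holds for $s=3/2+6\delta\le2$, with $\delta>0$. We prove
it for $s-\delta$.

First let $f_*$ be a piece in $\cP_\beta(\mu)$ with levels at most
$h_0^{1+\delta}$. If $\lambda\ge\mu/C_1$, then $\|f_*\|^2\prec h_0^{-3/2}$.
Otherwise apply (\ref{scalar}) to $(i\Delta)^{-1}f_*$, and estimate the term
with $B_\beta$ by (\ref{Ps}) and (\ref{crude}). This gives
\[
\|f_*\|^2\prec Q\mu^{-2}\big(\mu+h_0^{2+2\delta}h_0^{1-s}\big)
\le2Qh_0^{-s+\delta}.
\]

Next let $f_*$ have levels in $(\kappa,2\kappa]$ with
$\kappa\ge h_0^{1+\delta}$. Then $\mu\le\kappa^{3(1-\delta)/2}\le\kappa$, so the
factor of largest momentum has type $\beta$. Use (\ref{choice}) with
$\alpha=\beta$ and $\ell=\kappa^{-1+6\delta}$. The resulting $K$ lies in
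$\cP_\beta(\mu)$ and has levels at least $\kappa/D$. Write
\[
K_\beta=(i\Delta+B_\beta)K-(B_\beta K-K_\beta)-i\Delta K .
\]
By (\ref{scalar}), (\ref{Ps}), (\ref{p1}) and (\ref{p3}),
\[
\kappa^2\|f_*\|^2\prec Q\big(\ell^{-1/2}+\mu\ell
+\kappa^{2-s}(\kappa\ell)^{1/2}+\mu^2\ell\kappa^{-s}\big)
\prec Q\kappa^{2-s+3\delta}.
\]
On this piece $\kappa\ge ch_\mu^{1+\delta}$, and
$(s-3\delta)(1+\delta)\le s-\delta$. So (\ref{Ps}) holds for $s-\delta$.

Each repetition multiplies $s-3/2$ by $5/6$. Since $h_\mu\ge1/n$, finitely many
repetitions prove the lemma with any prescribed loss $n^\varepsilon$.
\end{proof}

\begin{lemma}\label{all}
The exponent $\sigma=5/3$ is valid.
\end{lemma}

\begin{proof}
Suppose $\sigma=5/3+3\delta$ is valid, with $0<\delta\le1/9$. As above, it is
enough to show that $\sigma-\delta$ is valid.

Levels up to $\lambda^{2/3}$ are covered by (\ref{eq}). Consider levels in
$(\kappa,2\kappa]$ with $\kappa\ge\lambda^{2/3}$. Where
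$|\Delta|>\kappa^{7/5}$, the weight in (\ref{W}) is at most
$C\kappa^{-\sigma+1/5}$, which suffices. Divide the remaining monomials
according to the type $\alpha$ of a factor of largest momentum, and let $f_*$ be
one of these pieces.

If $\alpha$ is a sound mode, put $\beta=\alpha$. Otherwise choose a sound mode
$\beta$ with $G^\alpha_{\beta\beta}\ne0$. Construct $K$ from (\ref{choice}) and
the polynomials $Z_p$ of type $\beta$, with $\ell=\kappa^{-2/3+\delta}$. Use
(\ref{split}) with $\mu=2\kappa$. We have $A^{\rm rest}Z_p=0$,
$|\Delta|\le C_1\mu$ on $K$, and $\lambda\ell\le\ell^{-1/2}$. Therefore
(\ref{eq}) and Lemmas \ref{prod} and \ref{nr} give
\[
\Big[i\Delta K+\sum_\gamma
\frac{G^\gamma_{\beta\beta}}{G^\beta_{\beta\beta}}K_\gamma\Big]
\prec\ell^{-1/2}+\ell^{1-e}+\kappa^{2-\sigma}(\kappa\ell)^{1/3}.
\]
The three terms on the right are powers of $\kappa$, with exponents
\[
\tfrac13-\tfrac\delta2,\qquad
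(\tfrac23-\delta)(\tfrac59-2\delta),\qquad
2-\sigma+\tfrac19+\tfrac\delta3 .
\]
Each is at least $2-\sigma+\delta=\frac13-2\delta$.

For $\gamma\ne\alpha$, both $|\Delta|$ and $h$ are comparable to $\kappa$ on
$K_\gamma$. By (\ref{W}), $[K_\gamma]\prec\kappa^{3-\sigma}$.

It remains to bound $[\Delta K]$. If $\beta=\alpha$, then
$|\Delta|\le\kappa^{7/5}$ on $K$, and
\[
[\Delta K]\prec\kappa^{14/5-\sigma}\ell\le\kappa^{2-\sigma+\delta}.
\]
If $\beta\ne\alpha$, then $|\Delta|$ is comparable to $\kappa$ on $K$, so
$K\in\cP_\beta(2\kappa)$. Lemma \ref{sound} gives
\[
[\Delta K]\prec\kappa^{5/3-\sigma}\cdot\kappa^2\cdot\ell/\kappa
=\kappa^{2-\sigma+\delta}.
\]
Since $G^\alpha_{\beta\beta}\ne0$, we conclude that
$\kappa^2\|f_*\|^2=[K_\alpha]\prec\kappa^{2-\sigma+\delta}$.
\end{proof}

\subsection{Proof of the Theorem and the Corollary}

From now on $\sigma=5/3$, so the prefactor in Lemma \ref{sound} is one. For a
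function $V$, let $\mathsf m_V$ be the spectral measure of the stationary
process $V(\omega(t))$. Then
\begin{equation}\label{spec}
\int\frac{\lambda\,\mathsf m_V(dy)}{\lambda^2+(y-\nu)^2}
=\mathrm{Re}\,\E[\bar V\,T^{-1}V]
\le\sup_{F\text{ admissible}}|\E[\bar FV]|^2 .
\end{equation}
To see the inequality, put $U_0=T^{-1}V$. The middle expression is
$\cE_\lambda(U_0)$. It is attained on the right by the $F$ defined through
$\E[\bar F\,TU]=\cE_\lambda(U_0,U)/\cE_\lambda(U_0)^{1/2}$ for all $U$.

Write $\varphi=\varphi_{\alpha k}$ and $V=(L-ic_\alpha k)\varphi$. For
$k\in\Lambda$, Lemma \ref{transfer} gives, whatever $\nu$ is,
\begin{equation}\label{last}
|\E[\bar F\varphi]|^2\prec1+[X_{\alpha k}],\qquad
|\E[\bar FV]|^2\prec k^2+[AX_{\alpha k}].
\end{equation}

\begin{proof}[Proof of (\ref{surv})]
If $|k|>\eta$ the bound is trivial, as its left side is at most $4$. Otherwise
take $\lambda=1/t$ and $\nu=c_\alpha k$. We estimate the terms of
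$AX_{\alpha k}$. Branchings into different types contribute $|k|^{11/6}$ by
(\ref{W}) and (\ref{mixed}).

Let $\alpha$ be a sound mode. Branchings into two factors of a type
$\gamma\ne\alpha$ contribute $|k|^{14/9}$ by (\ref{equal}). The remaining term
$B_\alpha X_{\alpha k}$ lies in $\cP_\alpha(\lambda)$, and by Lemma \ref{sound}
\[
[B_\alpha X_{\alpha k}]\prec\frac{k^2}n\sum_q(|q|\vee|k|)^{-3/2}
\prec|k|^{3/2}.
\]

Let $\alpha$ be a heat mode. A branching into two factors of the same type
$\beta$ occurs only for sound modes $\beta$. Its result lies in
$\cP_\beta(\mu)$ with $\mu=\lambda\vee|k|$, and by Lemma \ref{sound} it
contributes
\[
\frac{k^2}n\sum_q(|q|\vee\mu^{2/3})^{-3/2}\prec k^2\mu^{-1/3}\le|k|^{5/3}.
\]

In both cases $|\E[\bar FV]|^2\prec|k|^{z_\alpha}$. Since
$|\int_0^te^{iys}ds|^2\le5/(\lambda^2+y^2)$, (\ref{spec}) yields
\[
\E\Big|\int_0^te^{-i\nu s}V(\omega(s))\,ds\Big|^2\prec t|k|^{z_\alpha}.
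\]
This integral differs from $e^{-i\nu t}\varphi(t)-\varphi(0)$ by a martingale
of variance $2t\cE(\varphi)\le Ctk^2$.
\end{proof}

\begin{proof}[Proof of (\ref{decay})]
Take $\lambda=1/n$. We claim that $|\E[\bar F\varphi]|^2\prec|k|^{-z_\alpha}$
for every $\nu$ and every admissible $F$.

If $|k|>\eta$, then (\ref{move}) with $d=1$ gives the bound $Ck^{-2}\prec1$.
Let $k\in\Lambda$. If $|\nu|\le C_0|k|$, we use (\ref{last}) with Lemma
\ref{all} for a heat mode. For a sound mode we use Lemma \ref{sound} with
$\mu=\lambda\vee|c_\alpha k-\nu|$. If $|\nu|>C_0|k|$, then
$|\nu-c_\alpha k|\ge|k|$, and we write
\[
(\lambda+i\nu-ic_\alpha k)\varphi=T\varphi+V .
\]
Admissibility gives $|\E[\bar F\,T\varphi]|^2\le\lambda+Ck^2$. By (\ref{last}),
(\ref{crude}) with $s=2$ and $\|f\|_{h^2}\prec1$, we have
$|\E[\bar FV]|^2\prec|k|$. Hence $|\E[\bar F\varphi]|^2\prec|k|^{-1}$, and the
claim is proved.

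By (\ref{spec}), $\mathsf m_\varphi(I)\prec|k|^{-z_\alpha}/n$ for every interval
$I$ of length $1/n$. Let $b$ be supported in $[0,n]$, with Fourier transform
$\hat b$. Using
$\sup_I|\hat b|^2\le C\int_I(n|\hat b|^2+n^{-1}|\hat b'|^2)$ and Plancherel's
identity,
\[
\E\Big|\int b(t)\varphi(t)\,dt\Big|^2=\int|\hat b|^2\,d\mathsf m_\varphi
\prec|k|^{-z_\alpha}\int|b|^2 .
\]
Now (\ref{decay}) follows by the Schwarz inequality and duality in $b$.
\end{proof}

\begin{proof}[Proof of the Corollary]
Let $I^x$ be the translate of $I_\alpha(t)$ by $x$, and put
$y=\lfloor c_\alpha t\rfloor$. Conservation gives
\[
I^x-I^{x-1}=\phi^\alpha(\omega_x(0))-\phi^\alpha(\omega_{x+y}(t)).
\]
The spatial average of the $I^x$ has variance $O((t+t^2)/n)$. By translation
invariance and Parseval's identity, for $t\le n^{1/2}$,
\[
\Var\,I_\alpha(t)=\frac1n\sum_{k\ne0}
\frac{\E|e^{-iky}\varphi_{\alpha k}(t)-\varphi_{\alpha k}(0)|^2}
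{|1-e^{ik}|^2}+O(1).
\]
For $t\ge1$ the numerator is $\prec\min\{1,t|k|^{z_\alpha}\}$ by (\ref{surv})
and $|y-c_\alpha t|\le1$. Summation gives the upper bounds.

The numerator at time $s$ is also at least
$2-2|\E[\overline{\varphi_{\alpha k}(0)}\varphi_{\alpha k}(s)]|$. By
(\ref{decay}), its average over $s\in[0,t]$ is at least $1$ whenever
$t|k|^{z_\alpha}\ge4Cn^\varepsilon$. For $\varepsilon<a$, the sum over these
$k$ is at least $c(tn^{-\varepsilon})^{1/z_\alpha}$. As $\varepsilon$ is
arbitrary, the lower bound follows.
\end{proof}

\end{document}
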